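# Positive Lyapunov exponents for skew-shift Schrödinger operators with weak analytic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schrödinger operators with potentials sampled along the skew-shift are conjectured to have positive Lyapunov exponent at arbitrarily small coupling $\lambda$. We prove this on an arbitrarily large part of the band for an open set of trigonometric polynomials of degree one in the fibre variable. Given a frequency of bounded type and $\delta>0$, we construct such potentials whose exponent lies within a factor $1\pm\delta$ of the Figotin–Pastur value, at every energy with $\delta\le|E|\le2-\delta$ and for all small $\lambda\neq0$. The frequency, the potential and the set of energies are independent of $\lambda$. For the cosine potential, where the conjecture remains open, we obtain a lower bound of order $\lambda^2$ on intervals filling a fixed proportion of the band. The main tool is a convergence theorem for finite-scale exponents which is uniform on the length scale $\lambda^{-2}$ and needs no large deviation hypothesis.

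## 1 Introduction

A weak random potential in one dimension produces a positive Lyapunov exponent. For independent centred entries of variance $\lambda^2$, and energies $E$ away from the centre and edges of the band, the exponent is asymptotic to $\lambda^2/(2(4-E^2))$. This is the Figotin–Pastur law (Pastur and Figotin, 1992), which Chulaevsky and Spencer (1995) extended to potentials generated by hyperbolic maps. In contrast, the exponent of the weakly coupled almost Mathieu operator vanishes on the spectrum.

Potentials sampled along the skew-shift, such as $\lambda\cos(\pi\alpha n^2)$, lie between these cases. The dynamics has zero entropy and is not weakly mixing. Even so, since the work of Griniasty and Fishman (1988) the exponent has been expected to be positive at every coupling: see Bourgain (2005, Chapter 15) and Damanik (2017). Large coupling is covered by Herman (1983) and by Bourgain, Goldstein and Schlag (2001).

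At small coupling the known results are more restricted. Bourgain (2002) treated the cosine for a set of frequencies which shrinks with $\lambda$. Krüger (2009) obtained positivity at most energies for skew-shifts on tori of high dimension. Han, Lemm and Schlag (2018) gave a finite-size criterion for the golden mean, conditional on a large deviation estimate. Jian, Shi and Yan (2026) proved positivity at all couplings for monotone sampling functions with a jump, using both the monotonicity and the discontinuity.

The closest earlier work is due to Krüger (2012, 2013). He computed the exponent of CMV matrices with skew-shift coefficients and showed that its positivity is stable under perturbations of a size depending on the coupling. From that model he derived a trigonometric potential with positive exponent in a window around $E=0$, whose width again depends on the coupling. To our knowledge, no analytic potential over the two-dimensional skew-shift was known to have positive exponent throughout a fixed subinterval of $(-2,2)$ for all small couplings. We construct such potentials, and the set of energies can be any compact subset of $(-2,2)\setminus\{0\}$.

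We also compare with the CMV model. For an analytic potential, and at all but finitely many energies, the comparison has a relative error which does not vanish as $\lambda\to0$. It is therefore necessary to show that positivity survives a perturbation of fixed relative size, however small the exponent is. An argument losing even a factor $\log(1/\lambda)$ would fail. Two ingredients avoid such a loss. One is a bound for double Weyl sums over a triangle. The other is a multiscale argument which sees only ratios of length scales. The latter follows the general plan of Goldstein and Schlag (2001) and Bourgain and Jitomirskaya (2002) for shifts.

Section 2 states the results. Sections 3 and 4 control transfer matrices over lengths of order $\lambda^{-2}$. Section 5 sets up a general framework in which such lengths determine the exponent. Sections 6 and 7 apply it to our potentials and to the cosine, and Section 8 discusses what remains open.

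## 2 Main results of the paper

Write $e(t)=\exp(2\pi it)$ and $\mathbb T=\mathbb R/\mathbb Z$, and let $\|t\|_{\mathbb T}$ be the distance from $t$ to $\mathbb Z$. We say that $\alpha$ has *type* $\kappa\in(0,1)$ if $\|q\alpha\|_{\mathbb T}\ge\kappa/q$ for all integers $q\ge1$. The skew-shift is $T(x,y)=(x+\alpha,y+x)$, so that
$$T^n(x,y)=(x+n\alpha,\phi_n),\qquad \phi_n=y+nx+\tfrac12n(n-1)\alpha .$$
For a matrix function $A$ of $\omega=(x,y)$ put
$$A_n=(A\circ T^{n-1})\cdots(A\circ T)A,\qquad L_n(A)=\frac1n\int_{\mathbb T^2}\log\|A_n\|,\qquad L(A)=\lim_n L_n(A)=\inf_nL_n(A).$$
The Lyapunov exponent of $(Hu)_n=u_{n+1}+u_{n-1}+\lambda f(T^n\omega)u_n$ is
$$L(E,\lambda)=L(A),\qquad A=\begin{pmatrix}E-\lambda f&-1\\1&0\end{pmatrix}.\tag{1}$$
We consider sampling functions
$$f=2\operatorname{Re}\sum_{|s|\le r}d_s\,e(\phi_s),\qquad\text{with symbol}\quad D(\nu)=\sum_{|s|\le r}d_s\,e(s\nu).\tag{2}$$
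These are exactly the functions $2\operatorname{Re}(c(x)e(y))$ with $c$ a trigonometric polynomial. The symbol $D\equiv1$ gives $f=2\cos2\pi y$.

**Theorem 1 (Positivity across the band).** *Let $\kappa,\delta\in(0,1)$. There is a non-empty set of symbols, open among trigonometric polynomials in the $C^1$ norm, with the following property. For every $D$ in this set and every $\alpha$ of type $\kappa$, there is $\lambda_0>0$ such that*
$$(1-\delta)\frac{\lambda^2}{2(4-E^2)}\le L(E,\lambda)\le(1+\delta)\frac{\lambda^2}{2(4-E^2)}$$
*whenever $0<|\lambda|<\lambda_0$ and $\delta\le|E|\le2-\delta$.*

This follows from a criterion at a single energy $E=2\cos\pi\theta$, where $\theta\in(0,1)$. Put $G(\nu)=D(\nu+\theta)\overline{D(\nu)}$ and
$$\Phi_\theta(\nu)=\cot(\pi\nu)\big(G(\nu)-G(0)\big)-\cot(\pi(\nu+\theta))\big(G(\nu)-G(-\theta)\big).$$
If $\theta\equiv l\alpha \pmod 1$ for an integer $l$, let $B(\theta)=|\int_{\mathbb T}\Phi_\theta(\nu)e(-l\nu)\,d\nu|$. Otherwise let $B(\theta)=0$. This quantity measures a second-order resonance, and it vanishes for all but finitely many $\theta$.

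**Theorem 2 (Local criterion).** *For $\kappa,\delta\in(0,1)$ there is $\varepsilon>0$ with the following property. Let $\alpha$ have type $\kappa$, and suppose that $\theta_0\in(0,1)$ satisfies*
$$|D(0)|+|D(-\theta_0)|<\varepsilon|D(\theta_0)|,\qquad B(\theta_0)<\varepsilon|D(\theta_0)|^2.\tag{3}$$
*Then there are a neighbourhood $\Theta$ of $\theta_0$ and $\lambda_0>0$ such that, for $\theta\in\Theta$, $E=2\cos\pi\theta$ and $0<|\lambda|<\lambda_0$,*
$$\left|\frac{2(4-E^2)\,L(E,\lambda)}{\lambda^2|D(\theta)|^2}-1\right|\le\delta .$$

For example, take the three-term symbol $D(\nu)=2\cos(2\pi\nu+\pi/3)-1$ and $\theta_0=1/3$. Then $D(0)=D(-\theta_0)=B(\theta_0)=0$ and $D(\theta_0)=-3$. Hence, for every $\alpha$ of bounded type, $L(1,\lambda)\sim\frac32\lambda^2$, and $L(E,\lambda)\ge\lambda^2$ on a fixed neighbourhood of $E=1$ for all small $\lambda$.

The cosine does not satisfy (3), and for it we prove less.

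**Theorem 3 (The cosine).** *Let $f=2\cos2\pi y$, let $\alpha$ have type $\kappa$, and put $\mathcal R_\lambda(E)=(4-E^2)L(E,\lambda)/\lambda^2$. There are $c,C>0$, depending only on $\kappa$, such that the following holds for each compact interval $J\subset(-2,2)$ of positive length. The mean of $\mathcal R_\lambda$ over $J$ tends to $1$ as $\lambda\to0$. For all small $\lambda\ne0$ we have $\mathcal R_\lambda\le C$ on $J$, and $\mathcal R_\lambda\ge\frac12$ on a union of intervals of length $c\lambda^2$ which meets $J$ in measure at least $c|J|$.*

Throughout, $\alpha$ has type $\kappa$, and $C,c$ denote positive constants depending at most on $\kappa$. The translation $y\mapsto y+\frac12$ commutes with $T$ and changes the sign of $f$. Together with conjugation by $\operatorname{diag}(1,-1)$, this gives
$$L(E,\lambda)=L(E,-\lambda)=L(-E,\lambda).\tag{4}$$
We therefore assume $\lambda>0$.

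## 3 Generalities concerning products of matrices near the identity

For sequences $Z,Z'$ of complex $2\times2$ matrices define
$$X_{st}(Z)=\sum_{s\le j<t}Z_j,\qquad \mathbb X_{st}(Z,Z')=\sum_{s\le i<j<t}Z_jZ'_i,\qquad P_{st}(Z)=(I+Z_{t-1})\cdots(I+Z_s).$$
For $s<u<t$,
$$\mathbb X_{st}(Z,Z')=\mathbb X_{su}(Z,Z')+\mathbb X_{ut}(Z,Z')+X_{ut}(Z)X_{su}(Z').\tag{5}$$
Suppose that the sums of $Z$ and $Z'$ over every subinterval of $[s,t)$ of length $m$ have norms at most $a\sqrt m$ and $a'\sqrt m$. Repeated bisection in (5) then gives
$$\|\mathbb X_{st}(Z,Z')\|\le Caa'(t-s)\log(2(t-s)).\tag{6}$$
If the logarithm can be removed then the product is controlled. This is a standard estimate from rough path theory (Davie, 2008), and we include the proof.

**Lemma 4.** *Suppose that $\|X_{st}(Z)\|\le a\sqrt{t-s}$ and $\|\mathbb X_{st}(Z,Z)\|\le a^2(t-s)$ for $0\le s<t\le n$. Then $\|P_{0n}(Z)\|\le\exp(C(1+a^2n))$.*

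*Proof.* Put $\mathcal E_{st}=P_{st}-I-X_{st}-\mathbb X_{st}$ and $h=a\sqrt{t-s}$. We show by induction on $t-s$ that $\|\mathcal E_{st}\|\le30h^3$ when $h\le1/100$. This implies $\|P_{st}-I\|\le2h$.

If $t-s=1$ then $\mathcal E_{st}=0$. Otherwise choose $u$ with $u-s$ and $t-u$ at most $\frac23(t-s)$. By (5),
$$\mathcal E_{st}=\mathcal E_{su}+\mathcal E_{ut}+X_{ut}\mathbb X_{su}+\mathbb X_{ut}(X_{su}+\mathbb X_{su})+\mathcal E_{ut}(P_{su}-I)+(X_{ut}+\mathbb X_{ut})\mathcal E_{su}.$$
The norm is at most $30\sqrt{2/3}\,h^3+3h^3+120h^4\le30h^3$, as required.

If $a\le1/100$, divide $[0,n)$ into at most $1+Ca^2n$ intervals with $h\le1/100$. If $a>1/100$, use $(1+a)^n\le e^{100a^2n}$. ∎

## 4 Variations on the Hardy–Littlewood estimate

Since $\alpha$ has bounded type, every interval $I$ of integers and every real $\xi$ satisfy
$$\Big|\sum_{j\in I}e(\beta j^2+\xi j)\Big|\le C|I|^{1/2},\qquad\beta\in\{\pm\alpha/2,\pm\alpha\}\tag{7}$$
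(Hardy and Littlewood, 1914; Fiedler, Jurkat and Körner, 1977). We need a similar uniform bound for iterated sums. For random $\alpha$, such sums were studied by Cellarosi and Selk (2024).

A *chirp* is a sequence $w_j\,e(\pm\alpha j^2/2+\xi j)$, where $\xi$ is real and $w_j$ is monotone with values in $[0,e^{6\pi}]$.

**Lemma 5.** *If $a,b$ are chirps on an interval $I$, then*
$$\Big|\sum_{j\in I}a_j\Big|\le C|I|^{1/2},\qquad\Big|\sum_{i,j\in I,\ i<j}a_ib_j\Big|\le C|I|.$$

*Proof.* Each weight is $e^{6\pi}$ times an average of indicators of intervals, so the first bound follows from (7). For intervals $I_1,I_2$, the set $\{(i,j)\in I_1\times I_2:i<j\}$ is the disjoint union of the triangle over $I_1\cap I_2$ and at most two rectangles. Rectangles are covered by (7). It therefore suffices to take $I=[0,n)$ and
$$a_i=e(\sigma\alpha i^2/2+\xi i),\qquad b_j=e(\sigma'\alpha j^2/2+\xi'j),\qquad\sigma,\sigma'\in\{\pm1\}.$$

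Put $t=j-i$ and $u=(i+j)/2$. Let $w$ be the tent function with support $[\frac12,2]$ and peak $w(1)=1$. For integer $t$, the sum of $w(t/R)$ over $R=1,2,4,\dots$ is the indicator of $t\ge1$. So we must sum, over dyadic $R<2n$, the quantities
$$S_R=\sum_{0\le i,j<n}w(t/R)\,a_ib_j .$$
The function $w$ has integrable Fourier transform. Fourier inversion and (7) give $|S_R|\le Cn$, which handles the boundedly many $R\ge n/10$.

Let $R<n/10$. Let $\chi$ vanish outside $[R,n-1-R]$, equal $1$ on $[2R,n-1-2R]$, and be linear in between. On $[0,n-1]$ we have $1-\chi(u)=\psi(u/R)+\psi((n-1-u)/R)$ for a fixed trapezoidal function $\psi$. Each of these two terms confines $i,j$ to an interval of length $3R$. By Fourier inversion of $w$ and $\psi$, each contributes at most $CR$ to $S_R$. What remains is
$$S_R'=\sum_tw(t/R)\sum_{u\in t/2+\mathbb Z}\chi(u)\,a_{u-t/2}\,b_{u+t/2},$$
in which the constraint $0\le i,j<n$ holds automatically.

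If $\sigma=\sigma'$, the phase is $\sigma\alpha(u^2+t^2/4)$ plus a linear function. Once the parity of $t$ is fixed, the sum factorises. Partial summation and (7) give $|S'_R|\le C\sqrt{Rn}$, and the sum over $R$ is at most $Cn$.

If $\sigma=-\sigma'$, the phase is linear in $u$ with slope $\sigma'\alpha t+\xi+\xi'$. Let $\rho_t$ be the distance from this slope to $\mathbb Z$. Summing by parts up to twice bounds the inner sum by
$$C\min\{n,\ \rho_t^{-1},\ R^{-1}\rho_t^{-2}\}.$$
Call $t$ *resonant* if $\rho_t<\kappa/(4t)$. For $R/2<t<2R$ the slopes are more than $\kappa/(2R)$ apart modulo $1$. Hence the non-resonant $t$ in this range contribute at most $CR$, and the range contains at most two resonant $t$.

Let $t_1<\dots<t_m$ be the resonant values in $[1,n)$. Since $\rho_{t_k}+\rho_{t_{k+1}}\ge\kappa/t_{k+1}$, we have $\rho_{t_k}^{-1}\le2t_{k+1}/\kappa$ for $k<m$. Their total contribution over all $R$ is thus at most $C(n+\sum_kt_k)\le Cn$. ∎

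**Proposition 6.** *Let $0<g,\varepsilon\le1$, $\ell=\lceil g^{-2}\rceil$ and $n\le K\ell$, with $K$ a positive integer. Suppose that $Z=Z^0+Z^1+Z^2+Z^3$ on $[0,n)$, where:*

1. *each entry of $Z^0$ is a linear combination of two chirps with coefficients of modulus at most $g$, and the same holds for $Z^1$ with $\varepsilon g$ in place of $g$;*
2. *$\|Z^2_j\|\le2\varepsilon g^2$ for all $j$;*
3. *$\|X_{st}(Z^3)\|\le\varepsilon g\sqrt{t-s}/\log(2\ell)$ whenever $t-s\le\ell$.*

*Then $\|P_{0n}(Z)\|\le e^{CK}$ and $\|P_{0n}(Z)-P_{0n}(Z^0)\|\le\varepsilon e^{CK}$.*

*Proof.* Put $a_0=g$ and $a_1=a_2=a_3=\varepsilon g$. For $m=t-s\le\ell$ we have $g\sqrt m\le2$, and hence $\|X_{st}(Z^k)\|\le Ca_k\sqrt m$ for each $k$. We also have
$$\|\mathbb X_{st}(Z^k,Z^{k'})\|\le Ca_ka_{k'}m .$$
For $k,k'\le1$ this is Lemma 5. If one index is $3$, it follows from (6). If one index is $2$, sum the other sequence first and then use the triangle inequality.

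Thus, for complex $|z|\le1/\varepsilon$, the sequence $Z^0+z(Z-Z^0)$ satisfies Lemma 4 with $a=Cg$ on each interval of length at most $\ell$. Its product over $[0,n)$ is a polynomial in $z$ of norm at most $e^{CK}$ on this disc. Taking $z=1$ gives the first claim, and the Schwarz lemma gives the second. ∎

## 5 Uniform convergence of finite-scale exponents

We now show that if a cocycle is bounded up to length $\ell$, then its exponent is determined to accuracy $o(1/\ell)$ at a large fixed multiple of that length.

**Framework 7.** The map $A:\mathbb C^2\to SL(2,\mathbb C)$ is holomorphic and $\mathbb Z^2$-periodic. There are $S\ge1$ and an integer $\ell\ge1$ such that:

**A) Real structure.** $A(\mathbb R^2)\subset SU(1,1)$.

**B) Boundedness up to length $\ell$.** $\log\|A_n(x,y)\|\le S$ for $1\le n\le\ell$, $|\operatorname{Im}x|\le1/\ell$ and $|\operatorname{Im}y|\le2$.

**Theorem 8.** *For $\gamma\in(0,1)$ there is $K_0=K_0(\kappa,\gamma)$ such that, in Framework 7, every power of two $K\ge K_0$ satisfies*
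$$0\le L_{K\ell}(A)-L(A)\le4S\gamma/\ell .$$

For $n\ge\ell$ put
$$v_n=\frac{\ell}{2Sn}\log\|A_n\|,\qquad\Lambda(n)=\int_{\mathbb T^2}v_n .$$
The function $v_n$ is continuous and plurisubharmonic. Cutting $A_n$ into blocks of length at most $\ell$ gives
$$0\le v_n\le1\qquad\text{for }|\operatorname{Im}x|\le1/n,\ |\operatorname{Im}y|\le1.\tag{8}$$
Also $(A_n\circ T^j)A_j=(A_j\circ T^n)A_n$ and $\|A_j^{-1}\|=\|A_j\|$. So on $\mathbb T^2$, for $j\ge0$,
$$|v_n\circ T^j-v_n|\le(\ell+j)/n.\tag{9}$$

The first lemma shows that a small drop in $\Lambda$ forces concentration in $L^1(\mathbb T^2)$.

**Lemma 9.** *If $n\ge\ell$ divides $N$, then*
$$\|v_N-\Lambda(N)\|_1\le2\big(\Lambda(n)-\Lambda(N)\big)+C(n/N)^{1/4}.$$

*Proof.* By (8) and Lemma A.1(ii), translating $v_n$ by $h/n$ in $x$, or by $h$ in $y$, changes it by at most $C|h|^{1/2}$ in $L^1$. Let $R=\lceil(N/n)^{1/2}\rceil$, and let $F$ be the Fejér mean of $v_n$ of order $Rn$ in $x$ and $R$ in $y$. Then $0\le F\le1$, $\int F=\Lambda(n)$ and $\|F-v_n\|_1\le CR^{-1/2}$.

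Write $F=\Lambda(n)+F^{(0)}(x)+F^{(1)}(x,y)$, where $F^{(0)}$ has mean zero and $F^{(1)}$ has mean zero in $y$. Composition with $T^j$ moves the frequency $(l,m)$ to $(l+jm,m)$. Hence $F^{(1)}\circ T^j$ is orthogonal to $F^{(1)}$ for $|j|>2Rn$. Summing a geometric series for each frequency of $F^{(0)}$, we obtain
$$\Big\|\frac1N\sum_{j=0}^{N-1}F^{(1)}\circ T^j\Big\|_2^2\le\frac{4Rn+1}N,\qquad\Big\|\frac1N\sum_{j=0}^{N-1}F^{(0)}\circ T^j\Big\|_2\le\frac{Rn}{2\kappa N}.$$
So $W=N^{-1}\sum_{j=0}^{N-1}v_n\circ T^j$ satisfies $\|W-\Lambda(n)\|_1\le C(n/N)^{1/4}$.

Submultiplicativity gives $v_N\circ T^s\le\frac nN\sum_{0\le b<N/n}v_n\circ T^{s+bn}$. Averaging over $0\le s<n$ and using (9), we find $v_N\le W+2n/N$. The result follows because $\|v_N-\Lambda(N)\|_1=2\int(v_N-\Lambda(N))_+$. ∎

Subharmonicity can turn an $L^1$ bound into an exponential one, but by (8) only on strips of width about $1/N$ in $x$. The next lemma uses the dynamics to show that every such strip inherits the global $L^1$ bound.

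**Lemma 10.** *Suppose that $(\ell/N)^2\le\eta\le1$ and $\|v_N-\Lambda(N)\|_1\le\eta$. Then for all $t>0$,*
$$\big|\{\omega\in\mathbb T^2:|v_N(\omega)-\Lambda(N)|>t\}\big|\le C\exp(-ct\eta^{-1/6}).$$

*Proof.* Let $I=[x_0-2/N,x_0+2/N]$ and $J=\lceil\sqrt\eta N\rceil\le N$. The map $T^j$ preserves measure and carries $I\times\mathbb T$ onto $(I+j\alpha)\times\mathbb T$. The points $j\alpha$, $0\le j<J$, are $\kappa/N$-separated modulo $1$, so these strips cover each point at most $C$ times. By (9), $|v_N\circ T^j-v_N|\le2\sqrt\eta$ for $j<J$. Averaging over $j$ gives
$$\int_{I\times\mathbb T}|v_N-\Lambda(N)|\le\frac{C\eta}J+2\sqrt\eta\,|I|\le\frac{C\sqrt\eta}N .$$
Apply Lemma A.2 to $U(z_1,z_2)=v_N(x_0+z_1/N,z_2)$, and average the conclusion over $x_0$. ∎

We use the avalanche principle of Goldstein and Schlag (2001, Proposition 2.2). Let $B_1,\dots,B_M\in SL(2,\mathbb R)$, and let $\Gamma>M$ exceed an absolute constant. Suppose that for all $j$,
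$$\|B_j\|\ge\Gamma,\qquad\log\|B_{j+1}\|+\log\|B_j\|-\log\|B_{j+1}B_j\|<\tfrac12\log\Gamma .$$
Then
$$\Big|\log\|B_M\cdots B_1\|+\sum_{j=2}^{M-1}\log\|B_j\|-\sum_{j=1}^{M-1}\log\|B_{j+1}B_j\|\Big|\le\frac{CM}\Gamma.\tag{10}$$
The same holds in $SU(1,1)$, which is unitarily conjugate to $SL(2,\mathbb R)$.

*Proof of Theorem 8.* The numbers $\Lambda_k=\Lambda(2^k\ell)\in[0,1]$ decrease to $\Lambda_\infty=\ell L(A)/(2S)$. Call a pair $(k,m)$ *good* if
$$k\ge m\qquad\text{and}\qquad\Lambda_{k-m}-\Lambda_{k+1}\le2^{-m/4}.$$
Below, $m\ge m_0$, where $m_0$ is large in terms of $\kappa$ and $\gamma$.

Suppose that $(k,m)$ is good and $\Lambda_k\ge\gamma$, and put $n=2^k\ell$. Lemma 9, used with the smaller scale $2^{k-m}\ell$, shows that $v_n$ and $v_{2n}$ are within $C2^{-m/4}$ of their means in $L^1$. By Lemma 10, each is within $\gamma/20$ of its mean outside a set of measure
$$C\exp(-c\gamma2^{m/24})\le2^{-4m}.$$

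Let $M=2^i$ with $m+1\le i\le2m+3$. Take $B_j=A_n\circ T^{(j-1)n}$ and $\log\Gamma=0.9\gamma\cdot2S2^k$. Since $k\ge m\ge m_0$, we have $\Gamma>M$ and $\Lambda_k-\Lambda_{k+1}\le\gamma/20$. Outside a set of measure $2M2^{-4m}$, all $j$ therefore satisfy $\|B_j\|\ge\Gamma$ and
$$\log\|B_{j+1}\|+\log\|B_j\|-\log\|B_{j+1}B_j\|\le0.3\gamma\cdot2S2^k<\tfrac12\log\Gamma .$$
Divide (10) by $2S2^kM$ and integrate. On the exceptional set the normalised left side is at most $4$, by (8). This gives
$$|\Lambda_{k+i}+\Lambda_k-2\Lambda_{k+1}|\le\frac2M+\frac C\Gamma+8M2^{-4m}\le C2^{-m}.\tag{11}$$

Put $k'=k+2m+2$. Comparing $i=m+1$ with $i=2m+3$ in (11) shows that $(k',m+1)$ is good. Taking $i=2m+2$ shows that $\Lambda_{k'}\ge\Lambda_k-3\cdot2^{-m/4}$.

We may assume $3\sum_{m\ge m_0}2^{-m/4}\le\gamma$. If $(k,m_0)$ is good and $\Lambda_k\ge2\gamma$, the step above can then be repeated indefinitely, and it gives $\Lambda_k-\Lambda_\infty\le\gamma$. If $\Lambda_k<2\gamma$, then trivially $\Lambda_k-\Lambda_\infty\le2\gamma$.

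By the pigeonhole principle there is a good pair $(k,m_0)$ with $k\le k_*=(m_0+1)\lceil2^{m_0/4}\rceil$. By monotonicity the theorem holds with $K_0=2^{k_*}$. ∎

## 6 Application to potentials with an asymmetric symbol

Write elements of the Lie algebra $su(1,1)$ as
$$\langle p,q\rangle=i\begin{pmatrix}p&q\\-\bar q&-p\end{pmatrix},\qquad p\in\mathbb R,\ q\in\mathbb C .$$
Put $\mathsf N=\langle1,1\rangle$, so that $\mathsf N^2=0$, and put $R_\theta=\operatorname{diag}(e^{i\pi\theta},e^{-i\pi\theta})$. For $E=2\cos\pi\theta$, the cocycle (1) takes the following form in the basis $(1,e^{-i\pi\theta})$, $(1,e^{i\pi\theta})$:
$$R_\theta(I+\mu f\mathsf N)=R_\theta e^{\mu f\mathsf N},\qquad\mu=\frac\lambda{2\sin\pi\theta}.\tag{12}$$
We have $R_\theta^{-1}\langle p,q\rangle R_\theta=\langle p,e(-\theta)q\rangle$. For any matrix function $F$,
$$\big(R_\theta(I+F)\big)_n=R_\theta^n\,P_{0n}(Z),\qquad Z_j=R_\theta^{-j}(F\circ T^j)R_\theta^j.\tag{13}$$

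Let $\zeta=e(y)$. Trigonometric polynomials, including those written with complex conjugates, are extended holomorphically from $\mathbb R^2$. In this section $O(\cdot)$ may depend on $f$, $\alpha$ and $\theta_0$. It is uniform for $\theta$ near $\theta_0$, $|\operatorname{Im}x|\le1$ and $|\operatorname{Im}y|\le3$.

We first show that, to first order, only three values of the symbol matter.

**Lemma 11.** *There is an $su(1,1)$-valued trigonometric polynomial $Y$ such that*
$$\tilde A:=e^{-\mu Y\circ T}R_\theta e^{\mu f\mathsf N}e^{\mu Y}=R_\theta\exp\big(\mu F_1+\mu^2F_2+O(\mu^3)\big),$$
*where*
$$F_1=\big\langle D(0)\zeta+\overline{D(0)\zeta},\ D(\theta)\zeta+\overline{D(-\theta)\zeta}\big\rangle .$$
*The function $F_2$ is $su(1,1)$-valued. It involves only the monomials $e(lx+my)$ with $|l|\le2r$ and $m\in\{0,\pm2\}$, with coefficients continuous in $\theta$. If $\theta\equiv l\alpha$, the coefficient of $e(lx)$ in its upper right entry has modulus $B(\theta)$.*

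*Proof.* Give a finite sum $a=\sum_sa_s\,\zeta\circ T^s$ the symbol $a(\nu)=\sum_sa_se(s\nu)$. Composition with $T$ multiplies the symbol by $e(\nu)$. For $\vartheta\in\{0,\pm\theta\}$, let $h_\vartheta$, $s_\vartheta$ and $t_\vartheta$ have the respective symbols
$$\frac{D(\nu)-D(\vartheta)}{e(\nu-\vartheta)-1},\qquad-i\cot(\pi(\nu-\vartheta))\big(D(\nu)-D(\vartheta)\big),\qquad D(\nu)+D(\vartheta).$$
All three are trigonometric polynomials of degree at most $r$.

Take $Y=\langle h_0+\bar h_0,\ h_\theta+\bar h_{-\theta}\rangle$ and put $Y^+=R_\theta^{-1}(Y\circ T)R_\theta$. Comparing symbols gives $Y^+-Y=f\mathsf N-F_1$, together with
$$Y^++Y=\langle s_0+\bar s_0,\ s_\theta+\bar s_{-\theta}\rangle,\qquad f\mathsf N+F_1=\langle t_0+\bar t_0,\ t_\theta+\bar t_{-\theta}\rangle .$$
Now $\tilde A=R_\theta e^{-\mu Y^+}e^{\mu f\mathsf N}e^{\mu Y}$. The Baker–Campbell–Hausdorff formula gives the stated expansion with
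$$F_2=\tfrac12[f\mathsf N,Y^++Y]-\tfrac12[Y^+,Y]=\tfrac14[f\mathsf N+F_1,\ Y^++Y].$$
The part of its upper right entry which does not depend on $y$ is
$$\tfrac12(t_\theta\bar s_0-s_\theta\bar t_0)+\tfrac12(s_0\bar t_{-\theta}-t_0\bar s_{-\theta}).\tag{14}$$

Suppose $\theta\equiv l\alpha$. The coefficient of $e(lx)$ in a product $a\bar b$ is
$$e\big(\tfrac12l(l-1)\alpha\big)\sum_sa_{s+l}\bar b_s\,e(s\theta)=\tau\int_{\mathbb T}a(\nu+\theta)\overline{b(\nu)}\,e(-l\nu)\,d\nu,$$
where $|\tau|=1$ and $\tau$ does not depend on $a,b$. On replacing each $a\bar b$ by $a(\nu+\theta)\overline{b(\nu)}$, the two terms of (14) become
$$i\cot(\pi\nu)\big(G(\nu)-G(0)\big)\qquad\text{and}\qquad-i\cot(\pi(\nu+\theta))\big(G(\nu)-G(-\theta)\big).$$
Their sum is $i\Phi_\theta(\nu)$, which proves the last claim. ∎

Keeping only the term $D(\theta)\zeta$ in $F_1$ gives the CMV model of Krüger (2013), up to a scalar factor. We need a finite-scale form of his formula for its exponent.

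**Lemma 12.** *Let $Z^0_j=\langle0,b\,e(\phi_j-j\vartheta)\rangle$, where $\vartheta$ is real and $|b|=g<1$. Then*
$$0\le\int_{\mathbb T^2}\log\|P_{0n}(Z^0)\|\le\log2 .$$

*Proof.* Fix $y$ and put $z=e(x)$. The off-diagonal entries of $Z_j^0$ are $\gamma_jz^j$ and $\bar\gamma_jz^{-j}$, where $|\gamma_j|=g$ and $\gamma_j$ does not depend on $z$. Write the first column of $P_{0n}$ as $(a_n,z^{-n}p_n)$. Then $a_0=1$, $p_0=0$ and
$$a_{n+1}=a_n+\gamma_np_n,\qquad p_{n+1}=z(p_n+\bar\gamma_na_n).$$
So $a_n$ is a polynomial in $z$ with $a_n(0)=1$. By induction, $|a_n|^2-|p_n|^2\ge(1-g^2)^n>0$ for $|z|\le1$. Hence $a_n$ has no zeros in the closed disc, and $\int\log|a_n|\,dx=0$. On $|z|=1$ we have $\|P_{0n}\|=|a_n|+|p_n|\in[|a_n|,2|a_n|]$. ∎

*Proof of Theorem 2.* Let $\varepsilon\le1$; its value is fixed below. Let $b_l(\theta)$ be the coefficient of $e(lx)$ in the upper right entry of $F_2$. Call $l$ *resonant* if $|l|\le2r$ and $l\alpha\equiv\theta_0$. There is at most one such $l$.

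By (3) and Lemma 11, we can choose a compact neighbourhood $\Theta\subset(0,1)$ of $\theta_0$ on which:

- $|D(0)|+|D(-\theta)|<\varepsilon|D(\theta)|$;
- $|b_l(\theta)|<\varepsilon|D(\theta)|^2$ if $l$ is resonant;
- $\theta\not\equiv l\alpha$ for all other $|l|\le2r$.

Put $g=\mu|D(\theta)|$ and $\ell=\lceil g^{-2}\rceil$. All statements below hold for small $\lambda$, uniformly in $\theta\in\Theta$.

Since $\langle p,q\rangle^2=(|q|^2-p^2)I$, the mean of $\frac12F_1^2$ over $\mathbb T^2$ is $c_\theta I$, where
$$c_\theta=\tfrac12\big(|D(\theta)|^2+|D(-\theta)|^2-2|D(0)|^2\big),\qquad|\mu^2c_\theta-\tfrac12g^2|\le\varepsilon^2g^2.\tag{15}$$
Let $\langle\beta,0\rangle$ be the mean of the diagonal part of $F_2$, and put $\theta'=\theta+\mu^2\beta/\pi$. Then
$$\tilde A=e^{\mu^2c_\theta}R_{\theta'}\big(I+\mu F_1+\mu^2F_3+O(\mu^3)\big),\qquad F_3=F_2+\tfrac12F_1^2-c_\theta I-\langle\beta,0\rangle .$$
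The diagonal entries of $F_3$ have mean zero, and its off-diagonal entries are those of $F_2$. By (13) with $\theta'$ in place of $\theta$,
$$\|\tilde A_n\|=e^{n\mu^2c_\theta}\|P_{0n}(Z)\|.\tag{16}$$

We check the hypotheses of Proposition 6 in two cases. In the first, $\omega$ is real and $n$ is arbitrary. In the second, $n\le\ell$ and $\omega$ lies in the domain of Framework 7B. In both cases $\operatorname{Im}\phi_j$ is monotone in $j$ and at most $3$ in modulus.

Let $Z^0$ come from the term $\mu\langle0,D(\theta)\zeta\rangle$, and let $Z^1$ come from the rest of $\mu F_1$. These satisfy hypothesis 1.

If there is a resonant $l$, let $Z^2$ come from the upper right entry $\mu^2b_le(lx)$ and its conjugate in the lower left. Otherwise put $Z^2=0$. Then $\|Z^2_j\|\le\varepsilon g^2e^{4\pi r/\ell}\le2\varepsilon g^2$, which is hypothesis 2.

Let $Z^3$ be the remainder, and sum it over an interval of length $m\le\ell$. Monomials containing $e(\pm2y)$ contribute $O(\mu^2\sqrt m)$, by (7) and partial summation. The other monomials give geometric series with frequencies $l\alpha$ for $l\ne0$, or $\pm(l\alpha-\theta')$ for non-resonant $l$. These frequencies stay away from $\mathbb Z$, so their contribution is $O(\mu^2)$. The error term contributes $O(\mu^3m)=O(\mu^2\sqrt m)$. Since $\mu\log(2\ell)\to0$, hypothesis 3 holds.

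Proposition 6 with $K=1$, together with (15) and (16), shows that $\tilde A$ satisfies Framework 7 with a constant $S$ *depending only on $\kappa$*. Take $\gamma=\delta/(32S)$, and fix a power of two $K\ge\max\{K_0(\kappa,\gamma),16/\delta\}$.

Let $n=K\ell$ and let $\omega$ be real. Taking determinants gives $\|P_{0n}(Z^0)\|\ge(1-g^2)^{n/2}\ge e^{-K}$. Now fix $\varepsilon=\varepsilon(\kappa,\delta)$ so that $\varepsilon^2\le\delta/8$ and the error $\varepsilon e^{CK}$ in Proposition 6 is at most $\frac12e^{-K}$. Then $\|P_{0n}(Z)\|$ and $\|P_{0n}(Z^0)\|$ agree within a factor $2$. Lemma 12 and (16) give
$$|L_n(\tilde A)-\mu^2c_\theta|\le2/n\le\delta g^2/8 .$$
Theorem 8 gives $|L(\tilde A)-L_n(\tilde A)|\le\delta g^2/8$. With (15) we obtain $|L(\tilde A)-\frac12g^2|\le\frac12\delta g^2$. This is the claim, because $L(\tilde A)=L(E,\lambda)$ and $g^2=\lambda^2|D(\theta)|^2/(4-E^2)$. ∎

*Proof of Theorem 1.* By (4) it suffices to consider $\delta\le E\le2-\delta$. This corresponds to $\theta$ in a compact interval $\Theta_*\subset(0,\frac12)$. Let $\varepsilon$ be given by Theorem 2 for $\kappa$ and $\delta/3$.

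Choose a smooth real function $\chi$ with compact support in $(0,\frac12)$ and $\chi=1$ on $\Theta_*$. Define a smooth function on $\mathbb T$ by
$$D_*(\nu)=\chi(\nu)\,e(M\nu^3),\qquad0\le\nu<1 .$$
For $\theta\in\Theta_*$ we have $|D_*(\theta)|=1$ and $D_*(0)=D_*(-\theta)=0$. The associated function $\Phi_\theta$ is supported in $(0,\frac12)$, where it equals
$$\big(\cot\pi\nu-\cot\pi(\nu+\theta)\big)\,\chi(\nu)\chi(\nu+\theta)\,e\big(M(\nu+\theta)^3-M\nu^3\big).$$
The amplitude is bounded in $C^1$, uniformly in $\theta\in\Theta_*$ and $M$. The phase has second derivative $6M\theta$. By van der Corput's lemma, all Fourier coefficients of $\Phi_\theta$ are bounded by a fixed multiple of $M^{-1/2}$. Fix $M$ so that they are less than $\varepsilon/2$.

The map $D\mapsto\Phi_\theta$ is continuous from $C^1$ to $L^\infty$, uniformly in $\theta$. So every trigonometric polynomial $D$ in a small $C^1$ ball about $D_*$ satisfies (3) at each $\theta_0\in\Theta_*$, and also $\big||D|^2-1\big|\le\delta/3$ on $\Theta_*$. Such polynomials exist by density. Apply Theorem 2 and cover $\Theta_*$ by finitely many of the resulting neighbourhoods. ∎

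## 7 Application to the cosine potential

Now let $f=2\cos2\pi y$. We treat $\theta\in\mathbb R$ and $\mu>0$ in (12) as independent parameters, and write $\mathcal L(\theta,\mu)$ for the exponent. It is $1$-periodic in $\theta$.

**Lemma 13.** *For all small $\mu$ we have $\mathcal L(\theta,\mu)\le C\mu^2$. For each $\delta>0$ there is $\varepsilon=\varepsilon(\kappa,\delta)>0$ such that, for all small $\mu$,*
$$|\mathcal L(\theta',\mu')-\mathcal L(\theta,\mu)|\le\delta\mu^2\qquad\text{if }\ \pi|\theta'-\theta|\le\varepsilon\mu^2\ \text{ and }\ |\mu'-\mu|\le\varepsilon\mu .$$

*Proof.* Write
$$R_{\theta'}(I+\mu'f\mathsf N)=R_\theta\big(I+\mu f\mathsf N+(\mu'-\mu)f\mathsf N+(R_{\theta'-\theta}-I)(I+\mu'f\mathsf N)\big).$$
Through (13), the last three terms give sequences $Z^0,Z^1,Z^2$ satisfying Proposition 6 with $g=\mu$ and $Z^3=0$. This holds in both cases considered in the proof of Theorem 2. Hence both cocycles satisfy Framework 7 with $\ell=\lceil\mu^{-2}\rceil$ and $S=C$. In particular $\mathcal L\le S/\ell\le C\mu^2$.

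By Theorem 8 there is $K=K(\kappa,\delta)$ such that both exponents are within $\delta\mu^2/3$ of their values at length $K\ell$. The two products of that length have norm at least $1$ and differ by at most $\varepsilon e^{CK}$. Choose $\varepsilon$ so that this is at most $\delta/3$. ∎

The next lemma is the Figotin–Pastur expansion at complex energy.

**Lemma 14.** *As $\mu\to0$, the functions $\mu^{-2}\mathcal L(\cdot,\mu)$ converge weak-$*$ to $1$ in $L^\infty(\mathbb T)$.*

*Proof.* Put $f_n=f\circ T^n$. For $|z|\le1$ define column vectors by $(a_0,p_0)=(1,0)$ and
$$\binom{a_{n+1}}{p_{n+1}}=\operatorname{diag}(1,z)\,(I+\mu f_n\mathsf N)\binom{a_n}{p_n}.$$
Then $|a_n|^2-|p_n|^2\ge1$, so $\log|a_n|$ is harmonic in $z$. At $z=e(-\theta)$ it differs by at most $\log2$ from the logarithm of the norm of the $n$-step product of (12). By bounded convergence, the Poisson integral of $\mathcal L(\cdot,\mu)$ at $z$ equals $\lim_nn^{-1}\int_{\mathbb T^2}\log|a_n|$.

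Fix $|z|<1$. The ratio $m_n=p_n/a_n$ lies in the unit disc and satisfies
$$m_{n+1}=z\,\frac{m_n-i\mu f_n(1+m_n)}{1+i\mu f_n(1+m_n)}.$$
With constants depending only on $z$, this gives first $m_n=O(\mu)$ and then
$$m_n=-i\mu\sum_{0\le j<n}z^{n-j}f_j+O(\mu^2).$$
Moreover,
$$\log|a_{n+1}/a_n|=\log|1+i\mu f_n(1+m_n)|=\tfrac12\mu^2f_n^2+\operatorname{Re}(i\mu f_nm_n)+O(\mu^3).$$
The $f_n$ are orthogonal in $L^2(\mathbb T^2)$ and $\int f_n^2=2$. So the Poisson integral equals $\mu^2+O(\mu^3)$.

The family $\mu^{-2}\mathcal L(\cdot,\mu)$ is bounded by Lemma 13. Each of its weak-$*$ limit points has Poisson integral identically $1$, and therefore equals $1$. ∎

*Proof of Theorem 3.* We have $\mathcal R_\lambda(E)=\mu^{-2}\mathcal L(\theta,\mu)$ with $\mu=\lambda/(2\sin\pi\theta)$. The upper bound is part of Lemma 13.

Given $\delta>0$, divide $J$ into finitely many short intervals, independently of $\lambda$, and freeze $\mu$ on each. By Lemma 13, this changes $\mathcal R_\lambda$ by at most $\delta$ if the intervals are short enough. Lemma 14 then shows that the mean of $\mathcal R_\lambda$ over $J$ tends to $1$.

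For small $\lambda$ that mean is at least $7/8$. Hence the set $\{E\in J:\mathcal R_\lambda(E)\ge3/4\}$ has measure at least $|J|/(8C)$. Let $E$ lie in this set and let $|E'-E|\le c\lambda^2$. The parameters of $E'$ satisfy $\pi|\theta'-\theta|\le4c\mu^2$ for small $\lambda$, and $\mu'/\mu\to1$ uniformly as $\lambda\to0$. If $c$ is small, Lemma 13 gives $\mathcal R_\lambda(E')\ge1/2$. ∎

## 8 Discussion

### 8.1 Spectral consequences

Every point of $[-2,2]$ lies within $|\lambda|\,\|f\|_\infty$ of the spectrum of $H$, and the density of states converges to the free one as $\lambda\to0$. The energies in Theorem 1 therefore carry almost all of the density of states when $\delta$ and $\lambda$ are small. By the Ishii–Pastur theorem (see Pastur and Figotin, 1992), for almost every $\omega$ they carry no absolutely continuous spectrum.

### 8.2 Further work and open questions

(a) We have not proved positivity at every energy for the cosine. Section 7 does reduce a lower bound of order $\lambda^2$ to an estimate of the mean of $\log\|A_n\|$ at one length $n$ of order $\lambda^{-2}$. The multiple of $\lambda^{-2}$ given by Theorem 8 is far too large for computation.

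(b) The centre and edges of the band are out of reach of Theorem 2. As $\theta$ approaches $0$, $\frac12$ or $1$, the points $\theta$ and $-\theta$ merge in $\mathbb T$, so the first inequality in (3) fails at these points. A different comparison model is needed there.

(c) Bounded type is used in (7) and in Lemmas 5, 9 and 10. For a typical frequency, large partial quotients occur near the scale $\lambda^{-2}$ for some arbitrarily small $\lambda$, and our constants degenerate at those couplings.

(d) We have not addressed Anderson localisation. The argument of Bourgain, Goldstein and Schlag (2001) removes a set of frequencies, and that set might contain all frequencies of bounded type.

## A Auxiliary results on subharmonic functions

The constants in this appendix are absolute. The first lemma is classical. The second is a local variant of the splitting lemma of Bourgain, Goldstein and Schlag (2001).

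**Lemma A.1.** *Let $\varphi\le0$ be subharmonic on $|z|<5$, with $\varphi(0)\ge-M$. Then:*

*(i) $|\{s\in[-1,1]:\varphi(s)<-t\}|\le Ce^{-ct/M}$ for $t>0$;*

*(ii) $\int_{-1}^1|\varphi(s+h)-\varphi(s)|\,ds\le CM|h|^{1/2}$ for real $|h|\le\frac12$.*

*Proof.* On $|z|<2$ the Riesz representation gives $\varphi(z)=\int\log|z-w|\,d\sigma(w)+H(z)$. Here $\sigma\ge0$ is supported in $|w|\le3$ and has mass at most $CM$, and $H$ is harmonic with $|H|+|\nabla H|\le CM$ (see Han, Lemm and Schlag, 2018, Section 2).

Part (i) follows from Jensen's and Markov's inequalities, since $\int_{-1}^1|s-w|^{-1/2}ds\le C$. Part (ii) follows by integrating the same bound for $\log|s-w|$ against $\sigma$. ∎

**Lemma A.2.** *Let $U$ be continuous and plurisubharmonic on $\mathbb C^2$, with $0\le U\le1$ where $|\operatorname{Re}z_i|\le2$ and $|\operatorname{Im}z_i|\le1$. Suppose that $\Lambda\in[0,1]$ and $\int_{[-2,2]^2}|U-\Lambda|\le\rho^3$. Then for $t>0$,*
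$$\big|\{\xi\in[-\tfrac12,\tfrac12]^2:|U(\xi)-\Lambda|>t\}\big|\le Ce^{-ct/\rho}.$$

*Proof.* We may assume that $\rho$ is small and that $t/\rho$ is large. Put $\Psi=(U-\Lambda)_+$, which is plurisubharmonic.

Consider the rectangle $[-2,2]\times[0,1]$ and a point $\xi+i\eta$ in it with $|\xi|\le1$. Harmonic measure on the base is dominated by the half-plane Poisson kernel $\mathcal P_\eta(\xi-s)\,ds$, and the other sides have harmonic measure at most $C\eta$. Applying this in each variable, for $z_i=\xi_i+i\eta_i$ with $|\xi_i|\le1$ and $0<|\eta_i|\le1$, gives
$$\Psi(z_1,z_2)\le\int_{[-2,2]^2}\mathcal P_{|\eta_1|}(\xi_1-s_1)\,\mathcal P_{|\eta_2|}(\xi_2-s_2)\,\Psi(s)\,ds+C(|\eta_1|+|\eta_2|).$$
The average of $\mathcal P_{|\eta|}(\xi-s)$ over a disc of radius $\rho$ is at most $1/\rho$. The sub-mean inequality on bidiscs of radius $\rho$ therefore gives
$$U\le\Lambda+C\rho\qquad\text{for }|\operatorname{Re}z_i|\le\tfrac34,\ |\operatorname{Im}z_i|\le10\rho.\tag{17}$$
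This excludes upward deviations.

Partition $[-\frac12,\frac12]^2$ into squares with side between $\rho/2$ and $\rho$. Each square $Q$ contains a point $\xi_Q$ with $U(\xi_Q)\ge\Lambda-4\rho$. For a real unit vector $\mathbf u$, (17) shows that $z\mapsto U(\xi_Q+2\rho z\mathbf u)-\Lambda-C\rho$ satisfies Lemma A.1 with $M\le C\rho$. Integrating part (i) in polar coordinates about $\xi_Q$ gives
$$|\{\xi\in Q:U(\xi)<\Lambda-t\}|\le C\rho^2e^{-ct/\rho}.$$
Summing over the squares completes the proof. ∎
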